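\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\met}{\mathrm{met}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Separating points using unipotent paths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The unipotent fundamental group has been a basic tool for studying points on curves since the work of Kim~\cite{Kim05,Kim09}. Let $X$ be a hyperbolic curve over a field $K$, and let $U$ be its $\Q_p$-pro-unipotent \'etale fundamental group at a rational base point. Sending a point to the torsor of paths which reach it from the base point defines the \emph{unipotent Kummer map}
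\[
  X(K)\longrightarrow H^1(G_K,U).
\]
When $K$ is $p$-adic and $X$ has good reduction, this map is computed by iterated Coleman integrals, through the Frobenius invariant path of Besser~\cite{Bes02}. Kim showed that its image is Zariski dense in the local Selmer variety. We are concerned here with its fibers. On a projective curve the abelian part of the map identifies two points exactly when their difference is torsion in the Jacobian. The resulting classes are the torsion packets of Coleman~\cite{Col85}, which are finite by a theorem of Raynaud~\cite{Ray83}. The problem is whether the rest of $U$ separates the points of a torsion packet. In other words, does the injectivity in Grothendieck's section conjecture survive unipotent completion?

Two neighboring problems have been solved. Mochizuki proved injectivity for the pro-$p$ fundamental group over sub-$p$-adic fields~\cite[Theorem~19.1]{Moc99}. This does not decide the unipotent case, because a path with coefficients in $\Q_p$ may have unbounded denominators. Betts and Dogra determined the fibers over local fields of residue characteristic different from $p$~\cite[\S1.3]{BD}. There the map remembers only the component of a semistable model to which a point reduces. To our knowledge the question has remained open both in residue characteristic $p$ and over number fields.

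We prove that \emph{the unipotent Kummer map is injective} for every hyperbolic curve over a finitely generated field of characteristic $0$, and for every hyperbolic curve over a finite extension of $\Q_p$ whose compactification has a Jacobian with potentially good reduction (Theorem~\ref{main}). The metabelian quotient of $U$ already suffices. It follows that Kim's unipotent Albanese map is an embedding in finite depth, and that Coleman functions separate the points of a projective curve of genus at least $2$ with good reduction. We do not treat $p$-adic local fields when the Jacobian has a toric part in its stable reduction.

The proof also settles a purely geometric question. Let $x\ne y$ be points on a projective curve of genus at least $2$ in characteristic $0$, and let $n\ge2$. Bresciani found a finite \'etale cover on which no difference of lifts of $x$ and $y$ is torsion of order prime to $n$. He asked whether one can make all these differences non-torsion~\cite[Theorem~1.7 and the paragraph following it]{Bre}. The answer is yes, and the cover can be chosen independently of $x$ and $y$. In fact, \emph{for every $d$ there is a finite \'etale cover on which each nonconstant rational function has more than $d$ distinct zeros and poles} (Corollary~\ref{cover}). For $d=2$ this is a cover all of whose torsion packets are single points.

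Here is the mechanism. Consider a $\Z_p$-tower of \'etale covers of $X$. A unipotent path sees only the formal neighborhood of the trivial character of the tower. However, the first homology of the tower is a finitely generated Iwasawa module, on which a large subgroup of $G_K$ acts linearly. Invariance under this subgroup therefore spreads from the trivial character to almost all characters of finite order, and Frobenius weights recover the rest of $G_K$. A Galois invariant path from $x$ to $y$ thus produces, high in the tower, rational functions whose zeros and poles lie above $x$ and $y$. To see that there are no such functions we use the Hodge--Tate differential $\omega_\lambda$ of the tower. On a small disc, a character of order $p^n$ is a connection of the shape $d+p^{-n}\omega_\lambda+O(1)$. Rouch\'e's theorem then forces the corresponding component of the logarithmic derivative of our function to vanish near every zero of $\omega_\lambda$. For a general tower these are too many zeros.

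Several ingredients have a history. The study of the metabelian fundamental group as an Iwasawa module goes back to Ihara~\cite{Iha86}, and was applied to Selmer varieties by Coates and Kim~\cite{CK10}. Our use of weights is close to that of Coates, Sujatha and Wintenberger~\cite{CSW01}. Lepage~\cite{Lep13,Lep23} used the zeros of $\omega_\lambda$ to control the reduction of cyclic covers. Lemma~\ref{avoid} is an elementary substitute for the Tate--Voloch type statements used in~\cite{Bre}.

Notation: $p$ is any prime and $C=\mathbb{C}_p$. We fix primitive $p^n$-th roots of unity $\zeta_n\in C$ with $\zeta_{n+1}^p=\zeta_n$. A smooth curve $X$ is written as $\Xb-S$, with $\Xb$ smooth and projective of genus $g$. The points of $S$ are the cusps, and $X$ is hyperbolic if $2g-2+|S|>0$. We write $G_F$ for the absolute Galois group of $F$, and $T_p$, $V_p$ for the integral and rational Tate modules. Recall that a finitely generated field of characteristic $0$ embeds in a finite extension of $\Q_p$.

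\section{Cyclic towers}\label{sec:towers}

This section collects what we need about $\Z_p$-towers. All varieties in it and in the next section are over $C$.

Let $W$ be a connected projective curve or an abelian variety. A class $\lambda\in H^1(W,\Z_p)$ defines a tower of $\Z/p^n$-torsors over $W$, which need not be connected. We denote by $\tau$ the deck transformation given by $1$. The direct image of the structure sheaf of the $n$-th torsor is $\bigoplus_{j\in\Z/p^n}L_n^j$, where $\tau^*$ acts on the line bundle $L_n^j$ by $\zeta_n^j$. Let $b_n$ be the class of $L_n$. By Kummer theory, $\lambda\mapsto(b_n)$ identifies $H^1(W,\Z_p)$ with $T_p\Pic^0(W)$.

Now take $W=\Xb$, smooth of genus $g\ge1$, and call the torsors $Y_n$. By a \emph{disc} we mean an affinoid subdomain $D\subset\Xb^{\mathrm{an}}$ with a coordinate $z$ identifying it with the closed unit disc. We write $\|f\|$ for the Gauss norm and put $\|f\,dz\|=\|f\|$. This norm is multiplicative and satisfies $\|f'\|\le\|f\|$. Line bundles on $D$ are trivial, so above $D$ the cover $Y_n$ has an equation $w^{p^n}=f_n$, with $f_n\in\cO(D)^\times$ and $w$ a generator of $L_n$.

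\begin{theorem}[Hodge--Tate map]\label{HT}
There is a $\Z_p$-linear map $\lambda\mapsto\omega_\lambda$ from $H^1(\Xb,\Z_p)$ to $H^0(\Xb,\Omega^1)$ whose image spans the target over $C$, and such that $\omega_\lambda=\lim df_n/f_n$ on every disc.
\end{theorem}

This is the edge map of the Hodge--Tate spectral sequence~\cite[Theorem~3.20]{Sch13}. It is onto after tensoring with $C$ because $H^2(\Xb,\cO)=0$. The formula on discs is its compatibility with Kummer theory~\cite[Lemma~3.24]{Sch13}; see also~\cite[\S1]{Lep23}.

The quotient $f_{n+1}/f_n$ is the $p^n$-th power of a unit, so $\|df_n/f_n-\omega_\lambda\|\le|p|^n$. Writing $\omega_\lambda=\theta\,dz$ on $D$, we get
\begin{equation}\label{dw}
  dw/w=(p^{-n}\theta+\epsilon)\,dz,\qquad \epsilon\in\cO(D),\quad \|\epsilon\|\le1.
\end{equation}

The next two lemmas allow us to put a tower in general position.

\begin{lemma}\label{generic}
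Let $B\to\Pic^0(\Xb)$ be an isogeny of abelian varieties, and let $O$ be a nonempty Zariski open subset of $H^0(\Xb,\Omega^1)$. There is an element $\lambda=(b_n)$ of $T_pB$, not divisible by $p$, such that the $b_n$ generate a Zariski dense subgroup of $B$ and the form $\omega_\lambda$ attached to the image of $\lambda$ lies in $O$.
\end{lemma}
\begin{proof}
The group generated by the $b_n$ is divisible, so its Zariski closure is an abelian subvariety $B'$, and $\lambda\in T_pB'$. There are countably many proper abelian subvarieties $B'$, and each $T_pB'$ is nowhere dense in $T_pB$. By Theorem~\ref{HT}, the $\lambda$ with $\omega_\lambda\notin O$ lie in the zero set of a nonzero polynomial, which is also nowhere dense. Apply Baire's theorem to the open set $T_pB-pT_pB$.
\end{proof}

\begin{lemma}\label{avoid}
Let $N$ be a commutative algebraic group, $B\subset N$ an abelian subvariety, and $\Xi\subset N$ a Zariski closed subset not containing $B$. Let $(b_n)\in T_pB$ generate a Zariski dense subgroup of $B$. Then there is a $p$-adic neighborhood $\cN$ of $0$ in $N(C)$ with the following property: for every large $n$ there is a $j$ prime to $p$ with $jb_n\notin\Xi(C)+\cN$.
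\end{lemma}
\begin{proof}
Let $\Gamma$ be the group generated by the $b_n$. No coset of $\Gamma$ in $B$ is contained in $\Xi$, so the sets $(\Xi-\psi)\cap B$, for $\psi\in\Gamma$, have empty intersection. As $B$ is noetherian, this remains true with $\psi$ running over $\Psi=\langle b_e\rangle$, for some $e$. Thus the closed subset $\Xi^*=\prod_{\psi\in\Psi}(\Xi-\psi)$ of $N^\Psi$ misses the diagonal copy of $B$.

The quotient map $q\colon N^\Psi\to N^\Psi/B$ is proper, so $q(\Xi^*)$ is closed, and it does not contain $0$. Choose $\cN=-\cN$ so small that $q(\cN^\Psi)$ misses $q(\Xi^*)$. If $b_n+\psi$ were in $\Xi(C)+\cN$ for all $\psi\in\Psi$, the diagonal image of $b_n$ would lie in $\Xi^*(C)+\cN^\Psi$, and applying $q$ would give a contradiction. Finally, for $n>e$ each $b_n+\psi$ has the form $jb_n$ with $j\equiv1\pmod p$.
\end{proof}

\section{Units in a tower}\label{sec:units}

We keep the notation $\Xb$, $\lambda$, $Y_n$. No assumption is made on the reduction of $\Xb$. Let $u$ be a rational function on $Y_n$ which is nonzero on every component, and let $j$ be an integer prime to $p$. Put
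\[
  \eta_j(u)=\sum_{i\in\Z/p^n}\zeta_n^{-ij}\,(\tau^i)^*\frac{du}{u}.
\]
This is a rational section of $L_n^j\otimes\Omega^1$ on $\Xb$. It has at most simple poles, and these lie below zeros or poles of $u$. As a form on $Y_n$, its residue at a point $t$ is
\begin{equation}\label{residue}
  \sum_{i\in\Z/p^n}\zeta_n^{-ij}\ord_{\tau^it}(u).
\end{equation}
Everything in this section rests on the following observation. Zeros are counted with multiplicity.

\begin{proposition}\label{rouche}
Let $D$ be a disc on which $\|\omega_\lambda\|>|p|^n$, with $n\ge1$. Suppose that $u$ has no zeros or poles above $D$ and that $\eta_j(u)\ne0$. Then $\eta_j(u)$ has at least as many zeros in $D$ as $\omega_\lambda$. If $u=1$ at all the points above some point of $D$, then $\eta_j(u)$ has at least one more zero in $D$.
\end{proposition}
\begin{proof}
Let $\xi$ be the Gauss point of $D$, and let $\xi'$ be a Berkovich point of $Y_n$ above it. The extension of completed residue fields $\mathcal H(\xi')/\mathcal H(\xi)$ is Galois, with group the stabilizer of $\xi'$. Both fields have value group $|C^\times|$.

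We claim that the inertia group is nontrivial. Otherwise the extension of valuation rings is \'etale. The derivation $d/dz$ preserves the valuation ring of $\mathcal H(\xi)$, so it would also preserve that of $\mathcal H(\xi')$. This would give $|w'/w|_{\xi'}\le1$, contradicting~\eqref{dw}.

The inertia group therefore contains the element $\sigma=\tau^{p^{n-1}}$ of order $p$. Put $v=\sigma^*u/u$. Scaling $u$ by a constant to have absolute value $1$ at $\xi'$, we see that $|v-1|_{\xi'}<1$. The points $\xi'$ form the Shilov boundary of the preimage of $D$. Hence $v-1$ has supremum norm less than $1$ on this preimage, and $\log v$ is an analytic function there. Write
\[
  \sum_{i\in\Z/p^n}\zeta_n^{-ij}(\tau^i)^*\log v=f\,w^j,\qquad f\in\cO(D).
\]
Differentiating and using~\eqref{dw}, we find
\[
  (\zeta_1^j-1)\,\eta_j(u)=\eta_j(v)=\bigl(jp^{-n}\theta f+j\epsilon f+f'\bigr)\,w^j\,dz.
\]
In particular $f\ne0$, and
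\[
  \|j\epsilon f+f'\|\le\|f\|<\|jp^{-n}\theta f\|.
\]
By Weierstrass preparation, $\eta_j(u)$ has exactly as many zeros in $D$ as $\theta f$. If $u=1$ above a point $s$, then $\log v=0$ above $s$, and so $f(s)=0$.
\end{proof}

\begin{theorem}\label{tower}
Let $d\ge1$ and suppose that $g>4d$. There are a class $\lambda$, with all $Y_n$ connected, and an integer $n_0$ for which the following holds. If $n\ge n_0$ and the zeros and poles of a rational function $u$ on $Y_n$ lie above at most $d$ points of $\Xb$, then a positive power of $u$ comes from $Y_{n_0}$.
\end{theorem}

Before proving this we draw the consequence mentioned in the introduction.

\begin{corollary}\label{cover}
Let $X$ be a smooth projective curve of genus at least $2$ over an algebraically closed field of characteristic $0$, and let $d\ge1$. There is a connected finite \'etale cover $Y\to X$ such that the divisor of every nonconstant rational function on $Y$ has more than $d$ points in its support. If $d\ge2$, the difference of any two distinct points of $Y$ has infinite order in $\Pic^0(Y)$.
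\end{corollary}
\begin{proof}
The curve and its finite \'etale covers are defined over the algebraic closure $k_0$ of a finitely generated field, and $k_0$ embeds in $C$. For fixed nonzero integers $m_i$, the tuples of distinct points $t_i$ of a cover with $\sum m_it_i$ principal form a variety over $k_0$. Its emptiness does not depend on the algebraically closed field, so we may work over $C$.

After passing to an \'etale cover we may assume that $g>4d$. Take $Y=Y_n$ as in the theorem, with $p^{n-n_0}>d$. A principal divisor supported on at most $d$ points is then invariant under the Galois group of $Y_n/Y_{n_0}$. This group acts freely and has more than $d$ elements, so the divisor is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tower}]
Let $J=\Pic^0(\Xb)$. By Bertini's theorem a general holomorphic form has simple zeros. Choose $\lambda=(b_n)\in T_pJ$ by Lemma~\ref{generic}, so that $\omega_\lambda$ has simple zeros $z_1,\dots,z_{2g-2}$. The $Y_n$ are connected because $\lambda$ is not divisible by $p$.

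Let $\Xi\subset J$ be the set of classes $[E-E']$, with $E$ and $E'$ effective of degree $2d$. It is closed of dimension at most $4d<g$. Let $\cN$ be given by Lemma~\ref{avoid}, applied with $N=B=J$. Choose disjoint discs $D_i\ni z_i$ so small that $\sum_{i\in I}[z_i'-z_i]\in\cN$ for every set of indices $I$ and all $z_i'\in D_i$. Choose $n_0$ so that, for $n>n_0$, we have $\|\omega_\lambda\|>|p|^n$ on every $D_i$ and there is a $j$ prime to $p$ with $jb_n\notin\Xi(C)+\cN$.

Fix such $n$ and $j$. Suppose that the zeros and poles of $u$ lie above a set $\Sigma$ of $d$ points. We claim that $\eta_j(u)=0$. If not, choose a set $I$ of $2g-2-d$ indices $i$ for which $D_i$ misses $\Sigma$. Proposition~\ref{rouche} gives
\[
  \dv\eta_j(u)+\Sigma=\sum_{i\in I}z_i'+E,
\]
with $z_i'\in D_i$ and $E$ effective of degree $2d$. Subtracting $\dv\omega_\lambda$, we obtain
\[
  jb_n=\Bigl[E-\Sigma-\sum_{i\notin I}z_i\Bigr]+\sum_{i\in I}[z_i'-z_i]\in\Xi(C)+\cN,
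\]
contrary to the choice of $j$.

All the residues~\eqref{residue} therefore vanish. So for each $t\in Y_n$ the polynomial $\sum_{0\le i<p^n}\ord_{\tau^it}(u)\,T^i\in\Z[T]$ is divisible by the $p^n$-th cyclotomic polynomial. Its coefficients are then periodic with period $p^{n-1}$. This says that $\dv u$ is invariant under $\sigma=\tau^{p^{n-1}}$. Hence $\sigma^*u/u$ is a constant $p$-th root of unity, and $u^p$ comes from $Y_{n-1}$. Induction on $n$ completes the proof.
\end{proof}

In the next section we will not be free to enlarge the genus by passing to a cover. We therefore need a sharper statement for a fixed pair of points.

Let $X$ be of one of three \emph{basic types}: projective of genus at least $2$, of genus $1$ with one cusp, or $\mathbb P^1-\{0,1,\infty\}$. Let $x\ne y$ be points of $X$. If $g\ge1$, let $A_0$ be the Jacobian of $\Xb$ and put $a_0(z)=[z-x]$. If $g=0$, let $A_0=\Gm$ and put $a_0(z)=z/x$. Assume that $a_0(y)$ is a torsion point. Put $A=A_0/\langle a_0(y)\rangle$ and let $a\colon X\to A$ be the induced map, so that $a(x)=a(y)=0$.

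A surjection $\lambda\colon T_pA\to\Z_p$ defines a tower of isogenies $A_n\to A$ with kernels $\Z/p^n$. Let $X_n=X\times_AA_n$, and let $Y_n$ be its smooth compactification. Let $x_n$ and $y_n$ be the points $(x,0)$ and $(y,0)$ of $X_n$. The image of $\pi_1(X)$ in $T_pA$ is open, so if $k$ is large then $\tau^{p^k}$ preserves every component of every $X_n$. For such $k$ we put
\begin{equation}\label{Dnk}
  D_{n,k}=(1-\tau^{p^k})(y_n-x_n).
\end{equation}
Let $N_n$ be the generalized Jacobian of $Y_n$ with modulus the sum of the cusps of $X_n$, that is, the product of those of the components. The class of $D_{n,k}$ in $N_n$ is torsion if and only if there are an integer $m\ge1$ and a rational function $u$ on $Y_n$ such that
\begin{equation}\label{unit}
  \dv u=mD_{n,k},\qquad u=1\text{ at all the cusps of }X_n.
\end{equation}

\begin{proposition}\label{nontorsion}
There is a surjection $\lambda$ such that, for every $k$ as above, $D_{n,k}$ has infinite order in $N_n$ for all large $n$.
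\end{proposition}
\begin{proof}
Suppose first that $g\ge1$. Then $Y_n\to\Xb$ is \'etale. Let $X'$ be the nodal curve obtained from $\Xb$ by identifying $x$ with $y$, and let $\omega_{X'}$ be its dualizing sheaf. The map $a$ factors through $X'$. Let $B$ be the image of $A^\vee$ in $N=\Pic^0(X')$. The composition $A^\vee\to B\to\Pic^0(\Xb)$ is an isogeny.

By Lemma~\ref{generic} we may choose $\lambda\in T_pA^\vee$, not divisible by $p$, whose terms generate a Zariski dense subgroup and for which $\omega_\lambda$ vanishes at neither $x$ nor $y$. The bundle $L_n$ descends to $X'$, its fibers at $x$ and $y$ being identified by evaluation at $x_n$ and $y_n$. We now write $b_n\in B$ for its class on $X'$. Put
\[
  Z=\dv\omega_\lambda+S,\qquad
  \Xi=\{L\in N:\ H^0(X',\omega_{X'}(-Z)\otimes L)\ne0\}.
\]
The set $\Xi$ is closed by semicontinuity.

We check that $\Xi$ does not contain $B$. If $g=1$, let $t$ be the cusp. If $g\ge2$, let $t\ne x$ be a point with $h^0(t+y)=1$. Choose $L\in B$ whose pullback to $\Xb$ is $\cO(t-x)$. The sections of $\omega_{X'}(-Z)\otimes L$ are those sections of
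\[
  \Omega^1(x+y-Z)\otimes\cO(t-x)\cong\cO(t+y-S)
\]
whose residues at $x$ and $y$ are opposite under the gluing. The displayed bundle has a one-dimensional space of sections, spanned by $\omega_\lambda\otimes1$. This section has a pole at $x$ and none at $y$. Hence $L\notin\Xi$.

Let $\cN$ be given by Lemma~\ref{avoid}. Choose disjoint discs around the points of $Z$ which avoid $x$ and $y$. Take them so small that $[Z'-Z]\in\cN$ for every effective divisor $Z'$ supported in the discs and having the same degree as $Z$ in each. Let $n>k$ be so large that $\|\omega_\lambda\|>|p|^n$ on these discs and that there is a $j$ prime to $p$ with $jb_n\notin\Xi(C)+\cN$.

Suppose that $u$ satisfies~\eqref{unit}. By~\eqref{residue}, the residue of $\eta_j(u)$ at $y_n$ is $m(1-\zeta_n^{-jp^k})\ne0$, and its residue at $x_n$ is the negative of this. Thus $\eta_j(u)$ is a section of $\omega_{X'}\otimes L_n^j$ which does not vanish at the node. By Proposition~\ref{rouche}, whose last assertion we use at the cusp when $g=1$, its divisor is $Z'+E$. Here $Z'$ is as above and $E$ is an effective divisor on the smooth locus. Therefore
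\[
  jb_n=\bigl([Z+E]-[\omega_{X'}]\bigr)+[Z'-Z]\in\Xi(C)+\cN,
\]
a contradiction.

Now suppose that $g=0$, and take any surjection $\lambda$. The component of $X_n$ containing $x_n$ has a coordinate $v$ in which the map to $X$ is $v\mapsto v^M$, with $M$ a power of $p$. Its cusps are $0$, $\infty$ and the $M$-th roots of unity. The transformation $\tau^{p^k}$ multiplies $v$ by an $M$-th root of unity $\mu$ of order $p^{n-k}$. We take $n$ so large that this order is at least $3$.

Put $\alpha=v(x_n)$. If $y_n$ lies on the same component, put $\beta=v(y_n)$ and $h(v)=(v-\beta)/(v-\alpha)$. Otherwise put $h(v)=1/(v-\alpha)$. A function satisfying~\eqref{unit} equals $(h(v)/h(\mu^{-1}v))^m$ on this component, since the two have the same divisor and the same value at $0$. So $h(\zeta)/h(\mu^{-1}\zeta)$ is a root of unity for all $\zeta\in\langle\mu\rangle$.

Embed the field generated by $\mu$, $\alpha$ and $\beta$ in $\mathbb C$. Then $|h|$ takes the same finite nonzero value at three points of the unit circle. The M\"obius transformation $h$ therefore maps the unit circle to a circle centered at $0$, and so its zero and its pole are symmetric with respect to the unit circle. If $h=1/(v-\alpha)$, this gives $\alpha=0$, which is false. In the other case it gives $\beta\bar\alpha=1$. But $\beta/\alpha$ is a root of unity because $y/x$ is. Hence $|\alpha|=1$ and $\beta=\alpha$, which is false as well.
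\end{proof}

\section{Invariant paths}\label{sec:paths}

Let $X$ be a hyperbolic curve over $K$. Throughout this section we assume one of the following:
\begin{enumerate}
\item[(a)] $K$ is a finite extension of $\Q_p$ and the Jacobian of $\Xb$ has potentially good reduction;
\item[(b)] $K$ is finitely generated over $\Q$.
\end{enumerate}
Fix an embedding $\overline K\subset C$, and let $x,y\in X(K)$. Let $\pi$ be the pro-$p$ fundamental group of $X_{\overline K}$ at $x$, and let $P$ be the $\pi$-torsor of paths from $x$ to $y$. Let $U$ be the continuous $\Q_p$-Malcev completion of $\pi$, let $U_r$ be its largest $r$-step nilpotent quotient, and let $U_r^\met$ be the largest metabelian quotient of $U_r$. Pushing out $P$ gives torsors $P_r$ and $P_r^\met$, which we identify with their sets of $\Q_p$-points. The group $G_K$ acts on all of these. Our main result is the following.

\begin{theorem}\label{main}
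If $x\ne y$, then $P_r^\met$ has no $G_K$-fixed point for all large $r$.
\end{theorem}

\begin{corollary}\label{inj}
For any rational base point, two distinct points of $X(K)$ have distinct images in $H^1(G_K,U_r)$ for large $r$. In particular the unipotent Kummer map is injective.
\end{corollary}
\begin{proof}
An isomorphism between the torsors of paths from the base point to $x$ and to $y$ is given by composition with a unique element of $P_r$. If the isomorphism is equivariant, this element is fixed by $G_K$, and so is its image in $P_r^\met$.
\end{proof}

We prepare the proof with two lemmas on Kummer classes. The first is well known.

\begin{lemma}\label{kummer}
Let $N$ be a semi-abelian variety over a finite extension $F$ of $K$. Then $(V_pN)^{G_F}=0$, and the kernel of the Kummer map $N(F)\to H^1(G_F,V_pN)$ is the torsion subgroup.
\end{lemma}
\begin{proof}
We may embed $F$ in a finite extension of $\Q_p$ and work over that field. Then $N(F)$ has a subgroup of finite index of the form $\Z^s\times\Z_p^t$. So its torsion is finite, and the kernel of its map to $(\varprojlim N(F)/p^n)\otimes\Q$ is the torsion. The last group injects into $H^1(G_F,V_pN)$.
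\end{proof}

\begin{lemma}\label{weights}
Let $F$ be a finite extension of $K$. Let $A$ be $\Gm$ or an abelian variety over $F$, having potentially good reduction in case \textup{(a)}. Put $F_\infty=F(A[p^\infty])$. Let $N$ be any semi-abelian variety over $F$. If the Kummer class of $c\in N(F)$ vanishes in $H^1(G_{F_\infty},V_pN)$, then $c$ is torsion.
\end{lemma}
\begin{proof}
Put $V=V_pA$, and let
\[
  0\to V_pN\to W\to\Q_p\to0
\]
be the Kummer extension of $c$. By Lemma~\ref{kummer} it suffices to split it, and we are free to enlarge $F$. So we may assume that the Zariski closure $H$ of the image of $G_F$ in $GL(V\oplus W)$ is connected.

After a further finite extension there is an element $\phi\in H(\overline\Q_p)$ whose eigenvalues are Weil numbers, and which has two properties:
\begin{enumerate}
\item all its eigenvalues on $V$ have the same weight;
\item there is a subrepresentation $V'\subset V_pN$ on which all its weights are negative, such that $G_F$ acts trivially on $V_pN/V'$.
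\end{enumerate}
In case (b), take the Frobenius element at a closed point of good reduction, of residue characteristic different from $p$, on a model of $F$. Here $V'=V_pN$. In case (a), the representations $V$ and $W$ come from $1$-motives, so we may assume that they are semistable. The linear power of the crystalline Frobenius is a tensor automorphism of the fiber functor $D_{\mathrm{st}}$. Over $\overline\Q_p$ this functor is isomorphic to the forgetful one, and we obtain $\phi$. Property (1) follows from good reduction and~\cite{KM74}. Property (2) follows from Raynaud's uniformization, with $V'$ of weights $-1$ and $-2$; see~\cite{Ray94,CI99}.

Let $h$ be the operator which acts on each generalized eigenspace of $\phi$ as multiplication by the weight of the eigenvalue. The weight is a homomorphism on the group generated by the eigenvalues. Hence $h$ lies in the Lie algebra of the Zariski closure of $\langle\phi\rangle$, and so in $\operatorname{Lie}H\otimes\overline\Q_p$.

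By assumption the subrepresentation $W'=W^{G_{F_\infty}}$ maps onto $\Q_p$. Let $H'$ be the image of $H$ in $GL(V\oplus W')$, with Lie algebra $\mathfrak h'$. Let $\mathfrak g\subset\mathfrak h'$ be the Lie algebra of the image of $G_F$. Since $G_{F_\infty}$ acts trivially on $W'$, the algebra $\mathfrak g$ acts faithfully on $V$. Now $\mathfrak h'$ is the algebraic hull of $\mathfrak g$, so $[\mathfrak h',\mathfrak h']=[\mathfrak g,\mathfrak g]$ by Chevalley's theorem~\cite[Corollary~7.9]{Bor91}. Thus $[\mathfrak h',\mathfrak h']$ also acts faithfully on $V$. By (1), $h$ is a scalar on $V$. It follows that its image in $\mathfrak h'\otimes\overline\Q_p$ is central.

Since $H'$ is connected, the kernel $W_0$ of $h$ on $W'\otimes\overline\Q_p$ is stable under $G_F$. It maps onto $\overline\Q_p$. Its intersection with $V_pN\otimes\overline\Q_p$ meets $V'\otimes\overline\Q_p$ trivially, so by (2) this intersection is fixed by $G_F$. It is therefore zero by Lemma~\ref{kummer}. So $W_0$ splits the extension over $\overline\Q_p$, and the extension splits over $\Q_p$ as well.
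\end{proof}

We can now pass from paths to divisors.

\begin{proposition}\label{torsion}
Suppose that $X$ is of basic type over $K$, that $x\ne y$, and that every $P_r^\met$ has a $G_K$-fixed point. Then $a_0(y)$ is torsion. Moreover, for every surjection $\lambda\colon T_pA\to\Z_p$ there is a $k$ such that the divisor $D_{n,k}$ of~\eqref{Dnk} is torsion in $N_n$ for all $n$.
\end{proposition}
\begin{proof}
A fixed point of $P_1^\met$ trivializes the Kummer class of $a_0(y)$, so the first assertion follows from Lemma~\ref{kummer}. Thus $A$ and $a$ are defined over $K$. Put $K_n=K(A[p^n])$, $K_\infty=\bigcup K_n$ and $G_\infty=G_{K_\infty}$. The curve $X_n$, its deck transformations, and the points $x_n$ and $y_n$ are defined over $K_n$.

Let $R_n\subset X_n$ be the preimage of $\{x,y\}$, and let $E_n=H_1(X_{n,\overline K},R_n;\Z_p)$ be the relative \'etale homology. There is an exact sequence of $G_{K_n}$-modules
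\begin{equation}\label{relative}
  0\to T_pN_n\to E_n\xrightarrow{\ \partial\ }\Z_p[R_n].
\end{equation}
The connecting map sends a divisor supported on $R_n$, of degree $0$ on each component, to its Kummer class in $H^1(G_{K_n},T_pN_n)$. Indeed, lifting paths along multiplication by powers of $p$ on $N_n$ turns a relative cycle into a system of division points of its boundary.

Let $\Lambda=\Z_p[[\tau-1]]$ and $E=\varprojlim E_n$. The $\Lambda$-module $E$ is finitely generated. To see this, work over $\mathbb C$ and choose a finite cell complex homotopy equivalent to $X$ whose vertices are $x$ and $y$. The lifts of the edges then generate $E$. We have a boundary map
\[
  \partial\colon E\to\Lambda x_\infty\oplus\Lambda y_\infty,
\]
where $x_\infty=(x_n)$ and $y_\infty=(y_n)$. The group $G_\infty$ acts $\Lambda$-linearly on $E$, and trivially on the target of $\partial$.

Let $\delta$ be an element of $\pi$ or of $P$. Its image under $a$ is a loop, giving $a_*\delta\in T_pA$. Put $l(\delta)=\tau^{\lambda(a_*\delta)}$, and let $e(\delta)\in E$ be the class of the lift of $\delta$ which starts at $x_\infty$. For $\delta\in P$ we have
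\begin{equation}\label{boundary}
  \partial e(\delta)=l(\delta)\,y_\infty-x_\infty.
\end{equation}
If $\kappa\delta$ denotes a loop $\kappa\in\pi$ followed by $\delta$, then
\[
  e(\kappa\delta)=e(\kappa)+l(\kappa)e(\delta),\qquad l(\kappa\delta)=l(\kappa)l(\delta).
\]

Put $\widehat\Lambda=\Q_p[[\tau-1]]$ and $\Lambda_s=\widehat\Lambda/(\tau-1)^s$. The group
\[
  Q_s=(E\otimes_\Lambda\Lambda_s)\rtimes\bigl(1+(\tau-1)\Lambda_s\bigr)
\]
is a metabelian unipotent group over $\Q_p$. By the formulas above, $(e,l)$ defines a continuous homomorphism $\pi\to Q_s$ and a compatible map $P\to Q_s$, both $G_\infty$-equivariant. For large $r$, the universal property of the Malcev completion extends them to $G_\infty$-equivariant maps on $U_r^\met$ and $P_r^\met$. Likewise, $a_*$ extends to a $G_K$-equivariant map $P_r^\met\to V_pA$. Since $P$ is Zariski dense in $P_r^\met$, both~\eqref{boundary} and the formula $l=\exp(\lambda(a_*\delta)\log\tau)$ hold on $P_r^\met$.

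Let $\gamma\in P_r^\met$ be fixed by $G_K$. Then $a_*\gamma\in(V_pA)^{G_K}=0$, so $l(\gamma)=1$. Hence $e(\gamma)$ is a $G_\infty$-invariant element of $E\otimes_\Lambda\Lambda_s$ with boundary $y_\infty-x_\infty$. For each $s$, such elements form a nonempty finite-dimensional affine space over $\Q_p$. The Mittag-Leffler condition holds for these spaces, so there is such an element in $E\otimes_\Lambda\widehat\Lambda$.

The ring $\widehat\Lambda$ is the completion of the local ring of $\Lambda$ at $(\tau-1)$, so it is flat over $\Lambda$. As $\operatorname{End}_\Lambda(E)$ is noetherian, the invariants of $G_\infty$ are cut out by finitely many $\Lambda$-linear maps. Therefore
\[
  (E\otimes_\Lambda\widehat\Lambda)^{G_\infty}=E^{G_\infty}\otimes_\Lambda\widehat\Lambda.
\]
So the class of $y_\infty-x_\infty$ in the cokernel of $\partial|_{E^{G_\infty}}$ dies after tensoring with $\widehat\Lambda$. By faithful flatness of the completion over the local ring, there is a nonzero $f\in\Lambda$ with
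\[
  f\cdot(y_\infty-x_\infty)\in\partial(E^{G_\infty}).
\]

By Weierstrass preparation, $f$ vanishes at only finitely many $p$-power roots of unity. Choose a large $k$ such that all of these have order dividing $p^k$. Then $1-\tau^{p^k}$ is a multiple of $f$ in $\Q_p[\Z/p^n]$ for every $n$. Hence $D_{n,k}$ is the boundary of a $G_\infty$-invariant element of $E_n\otimes\Q_p$. By~\eqref{relative}, its Kummer class vanishes in $H^1(G_\infty,V_pN_n)$. Lemma~\ref{weights}, with $F=K_n$, shows that $D_{n,k}$ is torsion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
A fixed point of $P_r^\met$ maps to a fixed point in every smaller depth. So if the theorem fails, every $P_r^\met$ has a fixed point. This property survives finite extensions of $K$, and by functoriality it survives filling in cusps. We may therefore assume that $X$ is of basic type. Proposition~\ref{torsion} then contradicts Proposition~\ref{nontorsion}.
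\end{proof}

\begin{remark}
The hypothesis on the reduction in (a) is used only in Lemma~\ref{weights}, to make $V_pA$ pure. The curves $X_n$ are allowed to have any reduction.
\end{remark}

\section{Application: Coleman functions}\label{sec:coleman}

We finish by translating Theorem~\ref{main} into a statement about $p$-adic iterated integrals. Let $K$ be a finite extension of $\Q_p$. Let $\cX$ be the complement of an \'etale divisor in a smooth proper curve over $\cO_K$, with hyperbolic generic fiber $X$. Fix a base point in $\cX(\cO_K)$.

Let $U_r^\dR$ be the de Rham fundamental group in depth $r$, and let $\mathcal P_r\to X$ be the torsor of de Rham paths from the base point. The Hodge filtration gives a subtorsor $F^0\mathcal P_r$ under $F^0U_r^\dR$. A path $\gamma$ determines the coset of those $u\in U_r^\dR$ for which $\gamma u\in F^0\mathcal P_r$, and this defines a morphism
\[
  \varrho\colon\mathcal P_r\to U_r^\dR/F^0.
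\]
By~\cite[Corollary~3.2]{Bes02} there is a unique Frobenius invariant path $\gamma_z$ to each $z\in\cX(\cO_K)$. The \emph{unipotent Albanese map} of~\cite{Kim09} is $j_r(z)=\varrho(\gamma_z)$. It is analytic on each residue disc. By non-abelian $p$-adic Hodge theory, the Kummer map on $\cX(\cO_K)$ takes values in $H^1_f(G_K,U_r)$, and there is a bijection of this set with $(U_r^\dR/F^0)(K)$ which carries the Kummer map to $j_r$; see~\cite{Kim09,Ols11,Kim12,Sak17}.

\begin{theorem}\label{embedding}
For all large $r$, the map $j_r\colon\cX(\cO_K)\to(U_r^\dR/F^0)(K)$ is a closed embedding of $K$-analytic manifolds.
\end{theorem}
\begin{proof}
Cover the compact set $\cX(\cO_K)$ by finitely many affinoid discs, each inside a residue disc. On a product of two of them, the equations $j_r(z)=j_r(z')$ define a decreasing sequence of closed analytic subspaces. This sequence stabilizes because affinoid algebras are noetherian. So for large $r$, two points with the same image under $j_r$ have the same image in every depth, and they coincide by Corollary~\ref{inj}.

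The coordinates of $j_1$ are integrals of the forms in $H^0(\Xb,\Omega^1(S))$, and these forms have no common zero. Thus $j_r$ is an injective immersion of a compact manifold.
\end{proof}

On an affine curve the algebraic functions already separate points. On a projective curve the abelian integrals are constant on torsion packets, but we now see that the iterated ones are not. Recall from~\cite[\S4]{Bes02} how a Coleman function is specified. One gives a unipotent connection $M$, an $\cO$-linear map $M\to\cO$, and horizontal sections of $M$ on the residue discs which correspond under the Frobenius invariant paths.

\begin{corollary}
Let $X$ be a projective curve of genus at least $2$ over $K$ with good reduction and with $X(K)\ne\emptyset$. The $K$-valued Coleman functions which are regular on all of $X$ separate the points of $X(K)$. They are dense in the continuous functions $X(K)\to K$.
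\end{corollary}
\begin{proof}
Let $f$ be a regular function on the affine space $U_r^\dR/F^0$. Then $f\circ\varrho$ is a global section of the coordinate algebra of $\mathcal P_r$, which is a union of unipotent connections on $X$. So it lies in one of these, say $M^\vee$. Evaluation at the paths $\gamma_z$ gives horizontal sections of $M$ on the residue discs, and these correspond under the Frobenius invariant paths. Hence $f\circ j_r$ is a Coleman function on $X$. For large $r$, Theorem~\ref{embedding} shows that the functions $f\circ j_r$ form a $K$-algebra which separates points. Such an algebra is dense by the non-archimedean Stone--Weierstrass theorem~\cite{Kap50}.
\end{proof}

\end{document}
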